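# Isoparametric hypersurfaces in Grassmannians of two-planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isoparametric hypersurfaces of the real, complex and quaternionic Grassmannians of two-planes. These are the three infinite families of irreducible compact symmetric spaces of rank two. In the complex and quaternionic cases all examples are homogeneous. The complex quadric $Q^n$, $n\ge3$, contains inhomogeneous examples exactly when $n\equiv2\pmod 4$, and all of them come from Clifford modules.

## 1. Introduction

A hypersurface is *isoparametric* if, locally, it and its nearby parallel hypersurfaces have constant mean curvature. Homogeneous hypersurfaces are isoparametric.

### Previous results

The classification in compact symmetric spaces of rank one was recently completed by Domínguez-Vázquez, Mendes and Radeschi [DMR]. As they point out, after work of Christ, Lytchak, Kollross and Wiesendorf, the classification of polar foliations on simply connected symmetric spaces of compact type reduces to codimension one in higher rank. This is the case of isoparametric hypersurfaces [LR].

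In higher rank, Terng and Thorbergsson [TT] developed a structure theory, and Tang [Ta] restricted the multiplicities in rank two. Kollross [Ko] classified the homogeneous hypersurfaces of irreducible compact symmetric spaces. Inhomogeneous examples in noncompact spaces appear in [DS].

The complete classifications in higher rank that I know of concern products of two space forms: $S^2\times S^2$ [Ur], $H^2\times H^2$ [GMY], and more general products [dLP, CLY, LTY]. There are partial results for $S^n\times S^n$ [TW]. To my knowledge, no classification was known in any irreducible symmetric space of rank at least two.

### New results

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $d=\dim_{\mathbb R}\mathbb F$. Give the right vector space $\mathbb F^l$ the Hermitian product $x^*y$, and put $\langle x,y\rangle=\operatorname{Re}x^*y$. Let $G_2(\mathbb F^l)$, $l\ge4$, be the Grassmannian of two-planes. If $\mathbb F=\mathbb R$, we take oriented planes and $l\geq5$, so that $G_2(\mathbb R^l)=Q^{l-2}$. Write $[x,y]$ for the plane with orthonormal basis $x,y$.

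**Theorem A.** *A connected hypersurface of $G_2(\mathbb F^l)$, not necessarily complete, is isoparametric if and only if it is an open part of a regular level set of one of the following functions of $[x,y]$.*

1. $|v^*x|^2+|v^*y|^2$, *where $v$ is a unit vector.*
2. *For $\mathbb F=\mathbb C$:* $|(Jx)^*y|^2$, *where $J$ is an antilinear isometry with $J^2=-1$.*
3. *For $\mathbb F=\mathbb R$:* $\langle Jx,y\rangle$, *where $J$ is an orthogonal complex structure.*
4. *For $\mathbb F=\mathbb R$:* $\sum_{i=1}^m\langle J_ix,y\rangle^2$, *where $2\le m\le l/2$ and the $J_i$ are anticommuting orthogonal complex structures.*
5. *For $\mathbb F=\mathbb R$, $l=16$:* $\frac14\sum_{i=1}^9(\langle S_ix,x\rangle+\langle S_iy,y\rangle)^2$, *where the $S_i$ are anticommuting symmetric involutions.*

**Theorem B.** *The hypersurfaces in (1), (2), (3) and (5) are homogeneous. Those in (4) are homogeneous if and only if $m=3$ and $J_1J_2=\pm J_3$. Thus inhomogeneous examples exist exactly when $\mathbb F=\mathbb R$ and $4\mid l$.*

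This covers all but nine of the simply connected irreducible compact symmetric spaces of rank two. Those nine are not treated here.

### Method

We start from the idea used by Gao, Ma and Yao [GMY], following Urbano [Ur]. The Jacobi determinant of an isoparametric hypersurface is independent of the point. This forces the normal vector to have constant angle, and produces a tangent field in the kernel of the shape operator.

Section 3 carries this out in every simply connected symmetric space of compact type, by evaluating the determinant at imaginary times. In a Grassmannian, constant angle means that the normal vector has constant singular values. Section 4 treats normals of rank one. For normals of rank two, the whole family is transversal to many spheres, which gives topological restrictions (Section 5). What remains is algebra (Section 6).

Restriction to spheres was used for $S^n\times S^n$ in [TW]. The functions (4) are relatives of the Clifford constructions in [FKM, QT, TW].

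### Results quoted

**(Q1)** [Wa] Suppose a nonconstant smooth function on a closed connected Riemannian manifold satisfies $|\nabla F|^2=\kappa^2(1-F^2)$. Then $F^{-1}(\pm1)$ are submanifolds, and the Hessian of $F$ is $\mp\kappa^2$ on their normal spaces. The other levels are tubes around each of them, and $F=\cos\kappa r$, where $r$ is the distance to $F^{-1}(1)$.

**(Q2)** [Mü] Suppose a closed connected hypersurface divides $S^{\mu+1}$ into two disc bundles of ranks $m_\pm+1\ge2$. Then $g=2\mu/(m_++m_-)$ belongs to $\{1,2,3,4,6\}$, and $m_+=m_-$ if $g$ is odd. For an isoparametric hypersurface, $g$ is the number of principal curvatures, and $\cos gr$ extends to a homogeneous polynomial of degree $g$, the Cartan–Münzner polynomial. The focal submanifolds have principal curvatures $\cot(j\pi/g)$, $0<j<g$.

**(Q3)** The following holds for isoparametric families in spheres.

- If $g=3$, then $m_+=m_-\in\{1,2,4,8\}$. For $m_\pm=1$ the family consists of the orbits of the irreducible $SO(3)\subset SO(5)$ [Ca].
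- If $g=6$, then $m_+=m_-\in\{1,2\}$ [Mü, Ab].
- If $g=4$, then either the family is one of two homogeneous families with multiplicities $\{2,2\}$ and $\{4,5\}$, or its polynomial is, up to sign,
$$|z|^4-2\sum_{i=0}^p\langle P_iz,z\rangle^2,\qquad z\in\mathbb R^{2L},$$
with anticommuting symmetric involutions $P_i$ [CCJ, Ch]. In particular, there are finitely many congruence classes in each dimension.
- This Clifford family has multiplicities $(p,L-p-1)$, and $p$ is at most the Radon–Hurwitz number $\rho(L)$. The Clifford families $(5,2)$ and $(6,1)$ are congruent to the Clifford families $(2,5)$ and $(1,6)$ [FKM].

**(Q4)** [GH] Suppose a closed simply connected manifold $X$ is the union of two disc bundles of rank two with common boundary $\Sigma$. If at least one bundle is orientable, the homotopy fibre of $\Sigma\to X$ has the rational cohomology ring of $S^1\times S^1\times\Omega S^3$ or of $S^1\times S^3\times\Omega S^5$.

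## 2. The examples and the proof of Theorem B

By Witt's theorem, the levels of (1), (2) and (3) are orbits of the stabilizer of $v$, of $Sp(l/2)$ and of $U(l/2)$, respectively. Likewise, the levels of (4) are orbits of $Sp(l/4)Sp(1)$ when $m=3$ and $J_1J_2=\pm J_3$.

For (5), $h(x)=(\langle S_ix,x\rangle)_i$ is the Hopf map $S^{15}\to S^8$. The function equals $\frac12(1+\langle h(x),h(y)\rangle)$. It is invariant under $Spin(9)$, which is transitive on $S^{15}$. The stabilizer $Spin(7)$ of $x$ splits $x^\perp=\mathbb R^7\oplus\mathbb R^8$ and is transitive on $S^6\times S^7$. The function is the squared length of the $\mathbb R^7$-component of $y$, so its levels are orbits.

Let $\Phi$ be the function (4), and let $\Pi_x$ be the orthogonal projection onto the span of the $J_ix$. Then $\Phi=|\Pi_xy|^2=|\Pi_yx|^2$. The planes containing $x$ form a totally geodesic unit sphere $S^{l-2}$, and so do those containing $y$. Their tangent spaces at $[x,y]$ are orthogonal complements. Adding the two contributions gives
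$$|\nabla\Phi|^2=8\Phi(1-\Phi),\qquad \Delta\Phi=4m-4(l-1)\Phi .$$
So all the listed hypersurfaces are isoparametric.

We will twice use the following fact, obtained by taking Laplacians. If $T_1,\dots,T_n$ are traceless symmetric involutions of $\mathbb R^L$, then
$$\sum_i\langle T_ix,x\rangle^2\equiv c|x|^4\quad\Longrightarrow\quad 2n=c(L+2).\tag{2.1}$$

Suppose a regular level of $\Phi$ is homogeneous. Then a connected subgroup of $SO(l)$ preserves $\Phi$ and is transitive on all its levels, including $\Phi=0$ and $\Phi=1$. Since $\Phi$ determines the projections $\Pi_x$, the function
$$\psi([x,y])=\tfrac12\operatorname{tr}(\Pi_x\Pi_y)=\sum_{i<j}\langle J_iJ_jx,y\rangle^2$$
is constant on each level.

If $m=2$, then $l\ge8$. On $\Phi=0$, the function $\psi$ takes the value $1$ at $y=J_1J_2x$, and the value $0$ when $y\perp x,J_1x,J_2x,J_1J_2x$. This is a contradiction.

If $m\ge3$, the planes $[x,J_1x]$ lie in $\Phi=1$. Hence
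$$\sum_{2\le i<j}\langle J_1J_iJ_jx,x\rangle^2=c|x|^4 .$$
For $m=3$ this forces $J_1J_2J_3=\pm1$. For $m\ge4$, each symmetric involution $J_1J_iJ_j$ anticommutes with a further $J_k$ and is therefore traceless. So (2.1) gives $c=(m-1)(m-2)/(l+2)$. Evaluating at a common eigenvector of the commuting involutions $J_1J_2J_3,\ J_1J_4J_5,\dots$ gives $c\ge(m-2)/2$. Thus $2(m-1)\ge l+2$, contradicting $m\le l/2$. This proves Theorem B. ∎

It remains to show that the list in Theorem A is complete.

## 3. The Jacobi determinant and constant angle

Let $M=G/K$ be any simply connected symmetric space of compact type. Take $G$ simply connected, with a bi-invariant metric inducing that of $M$. For a hypersurface with unit normal $N$, extended along the normal geodesics, put
$$A=\nabla N,\qquad \Lambda=\sqrt{R(\cdot,N)N}.$$
Thus $\ker\Lambda$ consists of the tangent vectors commuting with $N$. In a parallel frame along a normal geodesic, the Jacobi tensor and its determinant are
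$$Y(t)=\cos t\Lambda+\frac{\sin t\Lambda}{\Lambda}A,\qquad D(t)=\det Y(t).$$
The parallel hypersurfaces have mean curvature $-D'/D$. So a connected hypersurface is isoparametric exactly when $D$ is independent of the point.

**Proposition 3.1.** *A connected isoparametric hypersurface $\Sigma\subset M$ is an open part of a regular level of an analytic function $F:M\to[-1,1]$ satisfying*
$$|\nabla F|^2=\kappa^2(1-F^2),\qquad \Delta F=-\tfrac{\kappa^2}{2}\big((2+m_++m_-)F+m_+-m_-\big),\tag{3.1}$$
*where $\kappa>0$ and $m_\pm$ are positive integers.*

*Proof.* **The zeros of $D$.** For nonreal $t$, the operator $\Lambda^{-1}\sin t\Lambda$ is invertible, and $\Lambda\cot t\Lambda+A$ has definite imaginary part. So all zeros of $D$ are real. There are zeros of both signs because the Ricci curvature is positive. As usual, the order $n$ of a zero $t_0$ is the focal multiplicity $\dim\ker Y(t_0)$.

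The map $p\mapsto\exp(t_0N_p)$ therefore has constant rank. It sends a small piece of $\Sigma$ onto a submanifold $P$ of codimension $n+1$. The velocities of the normal geodesics fill an open subset of the unit normal bundle of $P$.

Fix $q\in P$, and let $\vartheta$ be the Jacobian of the normal exponential map on $\nu_qP$. It is analytic, and $\vartheta(0)=1$. For an open set of unit vectors $v\in\nu_qP$,
$$D(t_0+t)=c\,t^n\vartheta(tv),$$
where $c$ is the leading Taylor coefficient of $D$ at $t_0$. By analyticity this holds on the whole unit sphere. Replacing $v$ by $-v$ gives $D(t_0-t)=(-1)^nD(t_0+t)$.

Consequently the zeros form a progression $-r_0+(\pi/\kappa)\mathbb Z$, with $0<r_0<\pi/\kappa$ and alternating multiplicities $m_+,m_-$. With $r=r_0+t$,
$$D(t)=\text{const}\cdot\sin^{m_+}(\kappa r/2)\cos^{m_-}(\kappa r/2).\tag{3.2}$$
Indeed, the quotient is an even, zero-free entire function of $r$ of order at most one, hence constant. It follows that $F=\cos\kappa r$ satisfies (3.1) near a point of $\Sigma$.

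**Extension.** We iterate the Laplacian, in the spirit of [Mü]. Subtracting a constant from $F$ gives a function $f$ with $\Delta f=-\beta f$, so $f$ is analytic. Let $X_i$ be the Killing fields of an orthonormal basis of $\mathfrak g$, and put
$$\phi_k=\sum_{i_1,\dots,i_k}(X_{i_1}\cdots X_{i_k}f)^2.$$
The $X_i$ commute with $\Delta$, and $|\nabla u|^2=\sum(X_iu)^2$. Hence $\phi_{k+1}=(\frac12\Delta+\beta)\phi_k$. By (3.1), $\Delta$ preserves the polynomials in $F$ of degree at most two. So $\phi_k^{1/2}\le BC^k$ for some constants $B,C$.

Lift $f$ to $G$. If a germ at $g_0$ satisfies these bounds, its Taylor series
$$f(\exp(X)g_0)=\sum_jX^jf(g_0)/j!$$
converges for all $X$. The germ thus extends to the ball about $g_0$ whose radius is the injectivity radius of $G$. Expanding the derivatives in the same way gives $\phi_k^{1/2}\le Be^{C|X|}C^k$ at $\exp(X)g_0$.

So $f$ continues analytically along every path, and hence to all of $G$. Since $K$ is connected, the extension descends to $M$. By analyticity, (3.1) holds everywhere, and $F$ is constant on the connected analytic hypersurface $\Sigma$. ∎

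By (Q1) and (3.1), $M_\pm=F^{-1}(\pm1)$ has codimension $m_\pm+1\ge2$. Hence the regular set $M\setminus(M_+\cup M_-)$ is connected. So is $M_\pm$, which is a deformation retract of $M\setminus M_\mp$. Each $M_\pm$ is analytic, being the image of a regular level under an analytic map of constant rank. From now on $r=\operatorname{dist}(\cdot,M_+)$ and $N=\nabla r$. Formula (3.2) holds at every regular point.

**Proposition 3.2.** *On the regular set:*

(a) *$A$ vanishes on $\ker\Lambda$, and $\operatorname{tr}\Lambda=\kappa(m_++m_-)/2$.*

(b) *All values of $N$ lie in one $G$-orbit in $TM$.*

(c) *If $H\in T_pM$ commutes with $N_p$, then $F(\exp_pH)=\cos\kappa(r(p)+\langle N_p,H\rangle)$.*

(d) *Suppose $N_p$ lies in the open positive Weyl chamber of a maximal abelian subspace $\mathfrak a$. Then the sum of the positive roots, with multiplicities, vanishes on $\mathfrak a\cap N_p^\perp$.*

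For compact hypersurfaces, (b) can also be deduced from the closedness of normal geodesics [TT].

*Proof.* (a) Write operators in blocks with respect to $\ker\Lambda\oplus\operatorname{im}\Lambda$, with indices $0,1$. Put
$$C=A_{00}-A_{01}(A_{11}-i\Lambda_{11})^{-1}A_{10}.$$
For $\lambda>0$ we have $\cot(is\lambda)\to-i$ exponentially as $s\to+\infty$. Taking a Schur complement therefore gives
$$D(is)=e^{s\operatorname{tr}\Lambda}\big(c\det(1+isC)+o(1)\big),\qquad c\ne0.$$
On the other hand, (3.2) gives $D(is)\sim c'e^{s\kappa(m_++m_-)/2}$ with $c'\neq0$. So the exponents agree and the polynomial $\det(1+isC)$ is constant. Thus $C$ is nilpotent.

The imaginary part of $(A_{11}-i\Lambda_{11})^{-1}$ is positive definite, so $\operatorname{Im}\operatorname{tr}C=0$ forces $A_{10}=0$. Then $A_{00}=C$ is real, symmetric and nilpotent, hence zero.

(b) An invariant polynomial $q$ of the isotropy representation defines a parallel tensor. Its gradient at $N$ commutes with $N$. By (a), $\nabla(q(N))=A(\operatorname{grad}q)(N)=0$. Invariant polynomials separate orbits, which proves (b).

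(c) Work in a parallel frame along $\exp(tH)$, so that $N'=AH$. By (b), the eigenvalues of $\Lambda$ are constant. By (a), locally
$$|N'|\le c|\Lambda H|=c|[N,H]|.$$
Gronwall's inequality gives $[N,H]=0$, and hence $N'=0$, for small $t$. So $r$ is affine along this geodesic for small $t$. The formula follows by analyticity.

(d) Let $T_p\in\mathfrak a\cap N_p^\perp$. The stabilizer of $N_p$ fixes $\mathfrak a$ pointwise. By (b), we can therefore define a vector field $T$ by requiring every pair $(N,T)$ to be $G$-conjugate to $(N_p,T_p)$. This is the analogue of the field $V=PN-CN$ of [GMY].

We have $\nabla T=\Theta A$, where $\Theta$ is multiplication by $\alpha(T)/\alpha(N)$ on the root space of $\alpha$. Since $AN=AT=0$, the vector fields $N$ and $T$ commute. Thus
$$N(\operatorname{div}T)=T(\operatorname{div}N)=0.$$
So $\operatorname{tr}(\Theta Y'Y^{-1})$ is a real constant for small real $t$, and hence as a meromorphic function of $t$. On $\operatorname{im}\Lambda$,
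$$Y'Y^{-1}=i\Lambda(E-1)(E+1)^{-1},\qquad E=e^{it\Lambda}(1-i\Lambda^{-1}A)(1+i\Lambda^{-1}A)^{-1}e^{it\Lambda}.$$
As $t\to+i\infty$, we have $E\to0$. The real constant therefore equals $-i\operatorname{tr}(\Theta\Lambda)$, and so $\operatorname{tr}(\Theta\Lambda)=0$. This is (d). ∎

### Specialization to Grassmannians

Now let $M=G_2(\mathbb F^l)$. Its tangent space at $V$ is $\operatorname{Hom}_{\mathbb F}(V,V^\perp)$, with metric $\operatorname{Re}\operatorname{tr}\phi^*\psi$. For orthonormal $x,y,u,v$, a maximal flat through $[x,y]$ is
$$\exp(\theta_1ux^*+\theta_2vy^*)=[x\cos\theta_1+u\sin\theta_1,\ y\cos\theta_2+v\sin\theta_2].$$
The positive roots are $\theta_1\pm\theta_2$, $\theta_i$ and $2\theta_i$, with multiplicities $d$, $d(l-4)$ and $d-1$. Their sum is
$$(\mu+d)\theta_1+(\mu-d)\theta_2,\qquad \mu:=d(l-1)-2.$$

By (b), $\kappa N$ has constant singular values $a\ge b\ge0$, with $a^2+b^2=\kappa^2$. The same holds for $\kappa$ times any unit normal of $M_\pm$. By (c), $F=\cos(c+a\theta_1+b\theta_2)$ on a flat tangent to $N$. The periods of the flat give
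$$a\pm b\in2\mathbb Z\quad(d=1),\qquad a,b\in2\mathbb Z\quad(d=2,4).\tag{3.3}$$
Parts (a) and (d) give
$$\begin{aligned}
(m_++m_-)\,a&=2(dl-2)&&\text{if }b=0,\\
(m_++m_-)\,a&=2\mu&&\text{if }a=b,\\
(m_++m_-)\,(a,b)&=2(\mu+d,\ \mu-d)&&\text{if }a>b>0.
\end{aligned}\tag{3.4}$$

## 4. Normal vectors of rank one

**Proposition 4.1.** *If $b=0$, the levels of $F$ are those of a function (1).*

*Proof.* Let $P$ be $M_+$ or $M_-$. Each normal space $\nu_VP$ is a real vector space of maps of rank at most one. Two rank-one maps with different kernels and different images have a sum of rank two. Hence the nonzero elements of $\nu_VP$ have a common kernel or a common image.

Both conditions define analytic subsets of $P$, so one of them holds on all of $P$. The isometry $V\mapsto V^\perp$ interchanges them. We may thus regard $P$ as a submanifold of $G_k(\mathbb F^l)$, with $k\in\{2,l-2\}$, such that
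$$\nu_VP=\{ux^*:u\in E_V\}.$$
Here $x\in V$ is a unit vector and $E_V\subset V^\perp$ is a real subspace.

Define the smooth map $\pi:P\to\mathbb FP^{l-1}$ by $\pi(V)=x\mathbb F$. Let $X_V\subset x^\perp$ be the image of $d\pi_V$, and write $V=x\mathbb F\oplus V'$ orthogonally. For $\phi\in T_VP$, the $V^\perp$-component of $d\pi(\phi)$ is $\phi x$. Therefore
$$X_V+V'\ \text{ is the real orthogonal complement of }E_V\text{ in }x^\perp.\tag{4.1}$$

Fix a unit vector $u\in E_V$, and let $W=(x\mathbb F+u\mathbb F)^\perp$.

**Claim.** *$X_V\cap W$ is $0$ or $W$.*

The space $\operatorname{Hom}(V',W\ominus V')$ commutes with $ux^*$. By Proposition 3.2(c), for every $V''\in G_{k-1}(W)$,
$$F\big((x\cos t+u\sin t)\mathbb F\oplus V''\big)=\pm\cos\kappa t.$$
So $V_1=x\mathbb F\oplus V''$ lies in $P$ and has $ux^*$ as a normal vector. In particular, $\pi(V_1)=\pi(V)$.

This construction can be performed smoothly along any curve in $P$ through $V$. It yields a curve through $V_1$ with the same image under $\pi$. Hence $X_V\subset X_{V_1}$, and equality follows by symmetry. By (4.1), $\dim(X_V+V'')$ is independent of $V''$. So is $\dim(X_0\cap V'')$, where $X_0=X_V\cap W$.

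The unitary group of $W$ is transitive on its unit sphere. By parametric transversality, a generic $V''$ satisfies $X_0\cap V''=0$ or $X_0+V''=W$. By constancy of dimension, the same alternative holds for all $V''$. Since $0<k-1<\dim_{\mathbb F}W$, every vector of $W$ lies in some $V''$ and is orthogonal to another. So $X_0=0$ or $X_0=W$, proving the claim.

Suppose some $E_V$ is not contained in an $\mathbb F$-line. By (4.1), $X_V\supset W$ is impossible, so $X_V\cap W=0$ for every unit $u\in E_V$. Since $\langle X_V,u\rangle=0$, this gives $\dim X_V\le d-1$. Hence
$$\dim E_V\ge d(l-k)-(d-1)>d.$$
Every $w\in X_V$ then satisfies $w^*u=0$ for some unit $u\in E_V$, and so $w=0$.

Thus $X_V=0$ and $\operatorname{codim}P=d(l-k)>d$. The argument now applies at every point of $P$, so $\pi$ is constant. By dimension, $P$ consists of all $k$-planes containing a fixed vector $v$. In $G_2(\mathbb F^l)$ this means $P=\{V\ni v\}$ or $P=\{V\perp v\}$. The tubes around $P$ are the levels of (1).

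It remains to exclude the possibility that every normal space of both $M_+$ and $M_-$ lies in a space $\{uqx^*:q\in\mathbb F\}$. Assume this, and follow a normal geodesic from a regular point. Let $0\ne w\in\ker Y(t_0)$. Then $Y'(t_0)w$ is normal to $M_\pm$ and orthogonal to the geodesic. So it lies in the eigenspace $\ker(\Lambda-2)$, which has dimension $d-1$.

Hence $Y(t)w=\frac12\sin(2(t-t_0))\,Y'(t_0)w$. Thus $w\in\ker(\Lambda-2)$ and $Aw=-2\cot(2t_0)w$. It follows that $D$ has at most $2(d-1)$ zeros in $[0,\pi)$, counted with multiplicity. By (3.2)–(3.4) it has $dl-2$, a contradiction. ∎

## 5. Normal vectors of rank two

Assume $b>0$. We postpone $G_2(\mathbb C^4)\cong G_2(\mathbb R^6)$ to the end of the paper, and prove the following in all other cases.

**Proposition 5.1.** *Either $a=b=2$, or $d=1$ and $a=b=1$.*

### Transversal maps

Call a map $\iota:X\to M$ from a closed connected manifold *transversal* if it is transversal to every level of $F$, including $M_\pm$. Then $F\circ\iota$ is a nonconstant Morse–Bott function whose only critical sets are $B_\pm=\iota^{-1}(M_\pm)$. So $X$ is the union of two disc bundles of ranks $m_\pm+1$ over $B_\pm$. The set $X\setminus B_\mp$ deformation retracts to $B_\pm$, which is therefore connected.

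For a unit vector $x$, let $\mathbb S_x\cong S^{\mu+1}$ be the unit sphere of $x^\perp$. Define $\iota_x(y)=[x,y]$ and $F_x=F\circ\iota_x$. A vector orthogonal to the image of $d\iota_x$ annihilates $y$, so it has rank at most one. Nonzero normals to the levels of $F$ have rank two. Hence $\iota_x$ is transversal, and (Q2) gives
$$g:=\frac{2\mu}{m_++m_-}\in\{1,2,3,4,6\}.$$
For $d=2$, the induced map $\mathbb CP^{l-2}\to M$ is also transversal.

**Lemma 5.2.** *If $d=1$, then $l$ is even. If $d=2$, then $m_+$ and $m_-$ are not both even.*

*Proof.* Let $d=1$. By Ehresmann's theorem, the hypersurfaces $F_x^{-1}(0)$ form a subbundle of the unit tangent bundle of $S^{l-1}$. So the boundary map $\pi_{l-1}(S^{l-1})\to\pi_{l-2}(\mathbb S_x)$ factors through $\pi_{l-2}(F_x^{-1}(0))$. It vanishes, because $F_x^{-1}(0)$ misses a point of $\mathbb S_x$. This boundary map is multiplication by $\chi(S^{l-1})$, so $l$ is even.

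If $d=2$ and both $m_\pm$ are even, then all levels of $F$ in $\mathbb CP^{l-2}$ have odd dimension. This gives $\chi(\mathbb CP^{l-2})=0$, which is false. ∎

**Lemma 5.3.** *Suppose $m_\pm=1$, and let $X\to M$ be transversal with $X$ simply connected. The normal bundle of $B_-$ is nonorientable if and only if its orientation character, extended to $X\setminus B_+$, is nontrivial on a meridian of $B_+$. This happens if and only if the normal bundle of $M_-$ is nonorientable. The same holds with the signs interchanged.*

*Proof.* The group $\pi_1(B_-)=\pi_1(X\setminus B_+)$ is normally generated by a meridian of $B_+$. This also applies to $X=M$. Meridians map to meridians, and orientation characters pull back to orientation characters. ∎

**Lemma 5.4.** *The case $M=G_2(\mathbb C^5)$, $m_\pm=1$ does not occur.*

*Proof.* Let $\mathcal F$ be the homotopy fibre of $F_x^{-1}(0)\to\mathbb S_x=S^7$. Suppose one of the two normal bundles is orientable. By (Q4), $H^*(\mathcal F;\mathbb Q)$ is infinite-dimensional and generated in degrees at most four. The derivation in the Wang sequence has degree $-6$, so it vanishes. Then $H^*(F_x^{-1}(0);\mathbb Q)$ is infinite-dimensional, which is absurd.

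So both normal bundles are nonorientable. By Lemma 5.3, the same holds in $M$ and in $X=\mathbb CP^3$.

Let $\mathcal O_\pm$ be their rational orientation systems. Let $U_\pm$ and $e_\pm$ be their twisted Thom and Euler classes. The squares $U_\pm^2$ define untwisted classes $u_\pm\in H^4(M;\mathbb Q)$ with disjoint supports, so $u_+u_-=0$. Through degree eight,
$$H^*(M;\mathbb Q)=\mathbb Q[c_1,c_2]/(c_1^4-3c_1^2c_2+c_2^2).$$
The relation is a quadratic form in $c_1^2,c_2$ that is irreducible over $\mathbb Q$. Thus $u_+=0$ or $u_-=0$. We show that both restrict nontrivially to $X$.

A regular level $\Sigma'\subset X$ is a circle bundle over each of the four-manifolds $B_\pm$. By Lemma 5.3, $\mathcal O_\pm$ is nontrivial on the fibres of $\Sigma'\to B_\mp$. Hence $H^*(\Sigma';\mathcal O_\pm)=0$. The Gysin sequence of $\Sigma'\to B_\pm$ then shows that
$$e_\pm\smile\ :H^j(B_\pm;\mathbb Q)\longrightarrow H^{j+2}(B_\pm;\mathcal O_\pm)$$
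is an isomorphism for all $j$. In particular, $e_\pm\ne0$ and $H^3(B_\pm;\mathbb Q)=0$.

Therefore $U_\pm^2=U_\pm e_\pm$ is nonzero in $H^4(X,X\setminus B_\pm;\mathbb Q)$. This group injects into $H^4(X;\mathbb Q)$, because $H^3(B_\mp;\mathbb Q)=0$. So both $u_\pm$ are nonzero, a contradiction. ∎

### Proof of Proposition 5.1

**Step 1: $a=b$.** Suppose $a>b$. By (3.4),
$$(m_++m_-)(a-b)=4d,\qquad a+b=2g,\qquad \frac{a+b}{a-b}=\frac\mu d .$$

Let $d\ge2$. By (3.3), $(a,b)$ is $(4,2)$, $(6,2)$, $(8,4)$ or $(10,2)$, so $\mu/d\in\{3,2,\frac32\}$. But $\mu/d=l-2\ge3$ for $d=2$, and $\mu/d=l-\frac32\ge\frac52$ for $d=4$. Thus $d=2$, $l=5$ and $g\in\{3,6\}$. By (Q2), either $m_\pm=2$ or $m_\pm=1$. Lemmas 5.2 and 5.4 exclude both.

Let $d=1$. Then $m_\pm=1$ and $g=l-3$. Since $l\geq5$ is even, $l=6$. In $\mathbb S_x=S^4$, Alexander duality gives $H_1(B_\pm;\mathbb Z_2)=\mathbb Z_2$. So both surfaces $B_\pm$ are projective planes, and their normal bundles are nonorientable.

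Fix an orthogonal complex structure $J$ on $\mathbb R^6$, and consider $\mathbb CP^2=\{[x,Jx]\}\subset M$. Its normal vectors are the $J$-antilinear maps $V\to V^\perp$, whose two singular values are equal. Since $a\ne b$, this $\mathbb CP^2$ is transversal. By Lemma 5.3, its critical sets are connected nonorientable surfaces. Then
$$3=\chi(\mathbb CP^2)=\chi(B_+)+\chi(B_-)\le2,$$
a contradiction.

So $a=b$, and (3.4) gives $a=b=g$. Since $\kappa N$ is $g$ times an isometric embedding $V\to V^\perp$,
$$|\nabla F_x|^2=g^2(1-F_x^2).$$
By (Q1), the focal points of a regular level of $F_x$ occur exactly where $F_x=\pm1$, at constant distances and with multiplicities $m_\pm$. Its principal curvatures are therefore constant. Thus **$F_x$ is the restriction of a Cartan–Münzner polynomial of degree $g$ on $x^\perp$.**

**Step 2: if $d=1$, then $g\le2$.** By Lemma 5.2, $\mu=l-3=g(m_++m_-)/2$ is odd. By (Q3), the only possibility with $g>2$ is $g=3$, $m_\pm=1$, $l=6$.

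In that case the cubics $F_x$ on $T_xS^5$ reduce the structure group of $TS^5$ to the irreducible $SO(3)\subset SO(5)$. This inclusion induces multiplication by $10$ on $\pi_3$. Indeed, the five-dimensional representation of $SU(2)$ has Dynkin index $20$, and $SO(5)\to SU(5)$ has index $2$.

The group $\pi_4(SO(3))$ is generated by the composite of a generator of $\pi_3$ with the order-two class $\eta\in\pi_4(S^3)$. So it maps to zero in $\pi_4(SO(5))$. Then $S^5$ would be parallelizable, which is false.

**Step 3: if $d\ge2$, then $g=2$.** By (3.3), $g$ is even. If $g=6$, then (Q3) gives $\mu\in\{6,12\}$. This forces $d=2$, and either $l=5$, $m_\pm=1$, or $l=8$, $m_\pm=2$. Lemmas 5.4 and 5.2 exclude these.

Suppose $g=4$. Let $\mathcal Q\to\mathbb FP^{l-1}$ be the bundle with fibres $x^\perp$. Let $\Gamma$ be the group of unit scalars. Its centralizer in $O=O(d(l-1))$ is $U=U(l-1)$ or $Sp(l-1)$. Each unitary frame of $x^\perp$ turns $F_x$ into a $\Gamma$-invariant Cartan–Münzner quartic on $\mathbb F^{l-1}$.

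The frame bundle is connected. By the finiteness in (Q3), all these quartics lie in one $O$-orbit. The $U$-orbits are open in the $\Gamma$-fixed set of that orbit: at a point with isotropy algebra $\mathfrak s$, the fixed set has tangent space $(\mathfrak o/\mathfrak s)^\Gamma=\mathfrak o^\Gamma/\mathfrak s^\Gamma$. So all the quartics are $U$-equivalent to a single quartic $\Phi$. Since the base is simply connected, the structure group of $\mathcal Q$ reduces to the identity component $H$ of the stabilizer of $\Phi$ in $U$.

Choose coordinates in which a maximal torus of $H$ is diagonal. Let $\mathfrak t$ be its Lie algebra and $W_H$ the Weyl group. The characteristic homomorphism is
$$\mathbb C[\mathfrak t_{\mathbb C}]^{W_H}=H^*(BH;\mathbb C)\longrightarrow H^*(\mathbb FP^{l-1};\mathbb C)=\mathbb C[h]/(h^l).$$
Here $h$ has degree $d$ and is chosen so that $c(\mathcal Q)=1+h+\dots+h^{l-1}$.

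The source is a polynomial algebra, so this map lifts to a graded homomorphism into $\mathbb C[h]$. Setting $h=1$ gives evaluation at some $Z\in\mathfrak t_{\mathbb C}$. Let $w_j$ be the weights of $\mathbb F^{l-1}$ as a complex representation. Then
$$\prod_j(s+w_j(Z))=1+s^{d/2}+\dots+s^{d(l-1)/2}.$$
So the numbers $\zeta_j=-w_j(Z)$ are distinct and have modulus one. We use the elementary fact that four complex numbers of modulus one with sum zero form two opposite pairs.

*Case $d=2$.* The $\zeta_j$ are the $l$-th roots of unity other than $1$. One of them, say $\zeta_1$, has its negative missing from this list: take $-1$ if $l$ is even, and any of them if $l$ is odd. Every monomial of $\Phi$ has the form $z_iz_j\bar z_p\bar z_q$ with $\zeta_i+\zeta_j=\zeta_p+\zeta_q$. Hence $\Phi$ depends on $z_1$ only through $|z_1|^2$.

*Case $d=4$.* The weights are restrictions of the weights $\pm\theta_j$ of the diagonal torus of $Sp(l-1)$. Their values at $Z$ are distinct, so the four weights in each monomial of $\Phi$ cancel in pairs. Thus $H$ contains the whole diagonal torus.

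Invariant polynomials of odd degree vanish at $Z$, since $h$ has degree four. So $-Z\in W_HZ$. As the numbers $\pm\theta_j(Z)$ are distinct, $-1\in W_H$. A connected subgroup of maximal rank in $Sp(l-1)$ is a block product of groups $Sp(k)$ and $U(k)$, and $-1\in W_H$ excludes unitary factors. Hence $H\supset Sp(1)^{l-1}$, and $\Phi$ depends only on the norms of the quaternionic coordinates.

In both cases $\Phi$ is invariant under reflection in a real hyperplane $e^\perp$, with $|e|=1$. Being even, it is also invariant under the geodesic symmetry of the sphere at $e$. So $e$ is a critical point. The focal submanifold through $e$ is invariant under this symmetry, and its second fundamental form therefore vanishes at $e$. By (Q2) its principal curvatures are $1,0,-1$, a contradiction. ∎

## 6. Degrees one and two

Suppose $g=1$, so that $d=1$. Extend $F$ to pairs of vectors as $|x\wedge y|\,F(\operatorname{span}(x,y))$. This function is skew-symmetric and linear in $y$. So it equals $\langle Jx,y\rangle$ with $J$ skew. Since $\max F_x=1$ for all unit $x$, the map $J$ is orthogonal. This is case (3).

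Suppose $g=2$. Then $F_x(y)=2|\Pi_xy|^2-1$, where $\Pi_x$ is the orthogonal projection onto an $\mathbb F$-subspace $E_x\subset x^\perp$. Put $L=dl$ and $m=\dim_{\mathbb R}E_x$. Replacing $F$ by $-F$ if necessary, we have $2\le m<L/2$. Define
$$R(x,y)=\tfrac12\big(1+F(\operatorname{span}(x,y))\big)\big(|x|^2|y|^2-|x^*y|^2\big),$$
with value zero on dependent pairs. For $d=1$ the orientation is irrelevant, since $F_x$ is even. The function $R$ is symmetric and quadratic in each variable, hence biquadratic. For unit $x$ it equals $|\Pi_xy|^2$.

Such a form is an Osserman curvature tensor with two eigenvalues. For $L\ne16$, Osserman tensors were classified by Nikolayevsky [Ni]. The following argument covers the two-eigenvalue case in all dimensions.

**Proposition 6.1.** *Let $R(x,y)=R(y,x)$ be a biquadratic form on $\mathbb R^L$. Suppose that, for every unit $x$, $R(x,y)=|\Pi_xy|^2$, where $\Pi_x$ is an orthogonal projection of rank $m$ with $\Pi_xx=0$. Assume $2\le m<L/2$. Then, on orthonormal pairs, one of the following holds, with $J_i$ and $S_i$ as in Theorem A:*

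(i) $R=\sum_{i=1}^m\langle J_ix,y\rangle^2$.

(ii) $L=16$, $m=7$, *and* $R=1-\sum_{i=1}^8\langle J_ix,y\rangle^2$.

(iii) $L=16$, $m=7$, *and $R$ is the function (5).*

*Proof.* Put $z=(x,y)\in\mathbb R^{2L}$ and $\Psi(z)=4R(x,y)$. The hypotheses give $|\nabla\Psi|^2=16|z|^2\Psi$ and $\Delta\Psi=8m|z|^2$. So $\Phi=|z|^4-2\Psi$ satisfies the Cartan–Münzner equations
$$|\nabla\Phi|^2=16|z|^6,\qquad \Delta\Phi=8(L+1-2m)|z|^2 .$$
It defines an isoparametric family with four principal curvatures and multiplicities $(m-1,L-m)$. These differ by at least two. By (Q3),
$$\Psi=\sum_{i=0}^{m-1}\langle P_iz,z\rangle^2\qquad\text{or}\qquad \Psi=|z|^4-\sum_{i=0}^{L-m}\langle P_iz,z\rangle^2.\tag{6.1}$$

In the first case, $\Psi$ vanishes at all points $(x,0)$, $(0,x)$ and $(x,x)$. Hence $\langle P_iz,z\rangle=2\langle J_ix,y\rangle$ with $J_i$ skew. The relations among the $P_i$ say that the $J_i$ are anticommuting complex structures. This is (i).

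In the second case, $\rho(L)\ge L-m>L/2$. So either $L=8$ and $m\in\{2,3\}$, or $L=16$ and $m=7$. For $L=8$, the congruences in (Q3) show that the first case also holds.

It remains to treat ten involutions $P_0,\dots,P_9$ on $\mathbb R^{32}$. Their $2^{10}$ ordered products form a basis of $\operatorname{End}(\mathbb R^{32})$. The product $\omega=P_0\cdots P_9$ is skew, satisfies $\omega^2=-1$, and anticommutes with each $P_i$. Write $P_u=\sum u_iP_i$ for $u\in\mathbb R^{10}$.

Let $\mathfrak s\subset\mathfrak{gl}(32,\mathbb R)$ be the Lie algebra of the stabilizer of $\Psi$. A matrix $T$ belongs to $\mathfrak s$ exactly when
$$|z|^2\langle Tz,z\rangle=\sum_i\langle P_iz,z\rangle\langle P_iz,Tz\rangle.$$
In particular, $P_i\in\mathfrak s$. If $T\in\mathfrak s$ is symmetric and traceless, taking Laplacians gives
$$\sum_iP_iTP_i=8T-\tfrac12\sum_i\operatorname{tr}(P_iT)P_i.$$
On a product of $k$ distinct generators, the left side is multiplication by $(-1)^k(10-2k)$. So only products with $k=1$ or $k=9$ occur in $T$. That is, $T=P_u+\omega P_v$. Moreover,
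$$T^2=|u|^2+|v|^2+\omega[P_v,P_u]$$
is scalar exactly when the $10\times2$ matrix $(u,v)$ has rank at most one.

Since $R(x,y+tx)=R(x,y)$ and $R$ is symmetric, $\Psi$ is invariant under $SL_2(\mathbb R)$. Hence $\mathfrak s$ contains the anticommuting symmetric involutions
$$\sigma(x,y)=(x,-y),\qquad\tau(x,y)=(y,x).$$
Every element of their span has scalar square. The corresponding matrices $(u,v)$ therefore have a common kernel or a common image. After rotating the $P_i$ by an element of $SO(10)$, we obtain
$$\tau=e^{\theta\omega}P_0,\qquad\text{and}\qquad\sigma=e^{\theta\omega}P_1\ \text{ or }\ \sigma=\pm\omega\tau.$$

We may replace the $P_i$ by $e^{\theta\omega}P_i=e^{\theta\omega/2}P_ie^{-\theta\omega/2}$ without changing (6.1). This is clear if $\sin\theta=0$. Otherwise $[\tau,P_0]=2\sin\theta\,\omega$ lies in $\mathfrak s$, so $e^{t\omega}$ preserves $\Psi$. Thus we may assume $\theta=0$.

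If $\sigma=P_1$, the remaining eight $P_i$ anticommute with $\sigma$ and $\tau$. They have the form $(x,y)\mapsto(-J_iy,J_ix)$, and (6.1) gives (ii).

If $\sigma=\pm\omega P_0$, then $P_1,\dots,P_9$ commute with $\sigma$ and anticommute with $\tau$. So $P_i=\operatorname{diag}(S_i,-S_i)$. Put $h(x)=(\langle S_ix,x\rangle)_i$. From $\Psi(x,0)=0$ we get $|h(x)|=|x|^2$. On orthonormal pairs, (6.1) now reads
$$4R=4-|h(x)-h(y)|^2=|h(x)+h(y)|^2.$$
This is (iii). ∎

### End of the proof of Theorem A

For $d=1$, Proposition 6.1 gives the families (4) and (5).

For $d\ge2$, the number $m$ is even, so (i) holds and $E_x=\operatorname{span}_{\mathbb R}(J_1x,\dots,J_mx)$. Let $I$ be multiplication by a unit imaginary scalar. Since $IJ_ix\in E_x\subset x^\perp$, the operator $IJ_i$ is skew. Thus $J_i$ anticommutes with $I$. This is impossible for $d=4$, since $J_i$ cannot anticommute with two imaginary units and also with their product.

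For $d=2$, the relation $IJ_1x\in E_x$ gives
$$\sum_{i=2}^m\langle J_iIJ_1x,x\rangle^2=|x|^4 .$$
If $m\ge3$, the symmetric involutions $J_iIJ_1$ are traceless. Then (2.1) gives $2(m-1)=L+2$, contradicting $m<L/2$. So $m=2$ and $E_x=\mathbb CJ_1x$, with $J_1$ antilinear. This is the family (2).

Finally, $G_2(\mathbb C^4)$ is homothetic to $G_2(\mathbb R^6)$. By the real case, the latter has exactly two families up to congruence, namely (1) and (3). The families (1) and (2) on $G_2(\mathbb C^4)$ are not congruent, since their focal codimensions are $(4,4)$ and $(2,4)$. So they are these two families. ∎
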